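# Lagrangian tori in abelian and Kummer surfaces via pseudoholomorphic cylinders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every homologically essential Lagrangian torus in a linear symplectic four-torus is smoothly isotopic to a linear torus, and likewise for disjoint unions of such tori. It follows that Luttinger surgery on them never yields an exotic symplectic Calabi–Yau surface, and that certain Lagrangian spheres and tori in Kummer $K3$ surfaces are unknotted. The proof foliates the four-torus by pseudoholomorphic cylinders and fits the foliation to the Lagrangian by stretching the neck.

## 1. Introduction

Mirror symmetry can classify Lagrangian submanifolds of a symplectic Calabi–Yau surface up to isomorphism in the Fukaya category. One would like a classification up to isotopy, but Floer theory does not produce isotopies. We construct them for the four-torus and, in some cases, for $K3$ surfaces.

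### 1.1 Context and questions

For certain Kähler $K3$ surfaces, Sheridan and Smith [SS] showed that every Lagrangian sphere is Fukaya-isomorphic to a vanishing cycle. Abouzaid and Smith [AS, Proposition 9.1] had shown that Floer cohomology cannot distinguish a Maslov-zero Lagrangian torus in the standard $T^4$ from a linear one. Building on both papers, Entov and Verbitsky [EV] proved that a Maslov-zero torus in any Kähler torus or $K3$ surface has non-zero, primitive homology class. The underlying geometric questions are:

- **(A)** [SS, (Q7)] Are Fukaya-isomorphic Lagrangian spheres in a $K3$ surface Hamiltonian isotopic?
- **(B)** Is every Maslov-zero Lagrangian torus in $T^4$ isotopic to a linear one?

Both have content already for smooth isotopy. Essential Lagrangian tori can be smoothly knotted in closed four-manifolds [V], and so can symplectic tori in primitive classes of a $K3$ surface [EtP].

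The closest positive results concern $T^*T^2$. There Eliashberg and Polterovich [EP] proved smooth unknottedness, Dimitroglou Rizell, Goodman and Ivrii [DGI] proved Hamiltonian unknottedness of exact tori, and Côté and Dimitroglou Rizell [CD] treated pairs of tori. Such results apply to a lift of a torus $L\subset T^4$ to the cover $T^2\times\mathbb R^2$. They do not keep the lift disjoint from its translates, so the isotopies do not descend. Their proofs use closed pseudoholomorphic curves, of which a very general complex torus has none.

### 1.2 Sample results

Let $X=\mathbb R^4/\mathbb Z^4$ carry a translation-invariant symplectic form $\omega$, and let $\iota(x)=-x$. A *linear torus* is a translate of a two-dimensional subtorus. A surface is *essential* if its integral homology class is non-zero.

**Theorem 1.1.** *Let $L\subset(X,\omega)$ be a finite disjoint union of essential Lagrangian tori. Some smooth isotopy of $X$ carries $L$ to a union of linear Lagrangian tori, and matches the Lagrangian framings. If $\iota(L)=L$, the isotopy can be chosen to commute with $\iota$.*

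By [EV], this answers the smooth form of (B) for every $\omega$. By Moser's theorem it covers every Kähler form on a complex two-torus.

**Corollary 1.2.** *Any manifold obtained from $(X,\omega)$ by Luttinger surgery on disjoint essential Lagrangian tori is diffeomorphic to a $T^3$-bundle over the circle.*

Let $K$ be the symplectic Kummer $K3$ surface obtained by smoothing the nodes of $X/\iota$. Its vanishing cycles are sixteen disjoint Lagrangian spheres $V_i$. Linear Lagrangian tori in $X$ give rise to Lagrangian tori and spheres in $K$, which we also call linear (Section 6.3).

**Theorem 1.3.**

1. *An essential Lagrangian torus in $K$ which misses every $V_i$ is smoothly isotopic to a linear torus.*
2. *A Lagrangian sphere in $K$ which meets four of the $V_i$ transversely, once each, and misses the others, is smoothly isotopic to a linear sphere.*

**Remark 1.4.** We do not settle (A). Our isotopies are smooth rather than Hamiltonian, and the proof of Theorem 1.3 needs its hypotheses on the $V_i$.

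### 1.3 Outlines

Fix a primitive class $\gamma\in H_1(X;\mathbb Z)$. The proof has two steps.

First, for any tame almost complex structure $J$, we construct a continuous action of $\mathbb C/\mathbb Z$ on $X$ with $J$-holomorphic orbits, whose circles represent $\gamma$ (Sections 3 and 4). The orbits need not close up. The action determines a smooth fibration $X\to T^2$ which is isotopic to a linear one.

Second, we stretch $J$ along $L$ (Section 5). The central estimate bounds the area of each orbit near each lift of $L$, independently of the stretching. It forces the action to become standard near $L$. Then $L$ meets fibres of $X\to T^2$ in simple closed curves, which can be straightened.

**Remark 1.5.** Several ingredients have precedents. Moser [Mo] found pseudoholomorphic foliations of tori near integrable structures, and Kruglikov [Kr] studied cylinders near a pseudoholomorphic torus. Bangert [Ba] used isoperimetric estimates to find an entire curve for every tame structure on a linear symplectic torus. Our boundary value problem draws on Gromov's foliations by spheres [Gr], Bramham's foliations by Floer cylinders [Br], and Chirka's log-Lipschitz equations [Ch]. Making a Lagrangian torus fibred by stretching is the strategy of [DGI].

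### 1.4 Further questions

Can the isotopy in Theorem 1.1 be made Lagrangian? The corresponding step in [DGI] uses inflation. Here the foliation need not preserve a transverse area form, and we do not control the homology classes of its invariant currents.

Can a Lagrangian sphere in $K$ be isotoped to meet the $V_i$ as few times as Floer theory allows? If so, the hypothesis of Theorem 1.3(2) would become Floer-theoretic.

## 2. Preliminaries

Until Section 6, $\omega$ is rational and a primitive $\gamma\in\mathbb Z^4$ is fixed.

### 2.1 Coordinates and action

After rescaling $\omega$, choose integral coordinates $(\theta,s,x_1,x_2)$ with $\gamma=\partial_\theta$ and
$$\omega=d\theta\wedge ds+b\,dx_1\wedge dx_2+ds\wedge\eta,$$
where $b>0$ and $\eta$ is a constant combination of $dx_1,dx_2$. On $\hat X=\mathbb R^4/\mathbb Z\gamma$ we have $\omega=d\lambda$, with $\lambda=-s\,d\theta+b\,x_1dx_2+s\eta$.

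The *action* of a closed curve $\ell\subset\hat X$ is $\mathcal A(\ell)=-\int_\ell\lambda$. If $\ell$ has class $n\gamma$ and Euclidean length $|\ell|$, and $|s-c|\le B$ along it, then
$$|\mathcal A(\ell)-nc|\le C(B+|\ell|)\,|\ell|.\tag{2.1}$$
We write $G=\mathbb C/\mathbb Z$, with coordinate $\zeta=\vartheta+i\sigma$.

### 2.2 Intersections

For non-constant $J$-holomorphic maps $u,v$, put $R(u,v)=\{(\zeta,\zeta'):u(\zeta)=v(\zeta')\}$. We use two facts from the local theory in dimension four [McD, MW].

**(P1)** An isolated point of $R(u,v)$ has positive intersection index, so it survives small perturbations. Near any other point, $u$ and $v$ factor holomorphically through a common injective germ, so $R(u,v)$ is a complex curve there.

**(P2)** If $J_n\to J$, an injective $C^\infty_{\rm loc}$-limit of $J_n$-holomorphic embeddings is an immersion. Indeed, a critical point of an injective germ forces double points on nearby immersed curves.

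### 2.3 Beltrami equations

An *elliptic equation* will mean $w_{\bar z}=H(z,w,w_z)$, where $H(z,w,p)$ is smooth, bounded with all its derivatives, and $k$-Lipschitz in $p$ for some $k<1$. Its $W^{1,4}$ solutions are smooth, with interior estimates. To see this, apply the $L^q$ theory of linear Beltrami equations [AIM] to difference quotients. This gives $W^{2,q}$ bounds for some $q>2$, after which Schauder theory applies.

Pseudoholomorphic graphs satisfy such equations. Let $(z,w)$ be positively oriented smooth coordinates. Consider the $J$-complex lines which project positively onto the $z$-plane, as graphs $dw=p\,dz+p'd\bar z$. Distinct complex lines meet positively. So $p$ ranges over an open set $D(z,w)$, and $p'=H^0(z,w,p)$ with $H^0$ smooth and $\|d_pH^0\|<1$.

Let $p_0(z,w)$ be smooth, with the closed $2\epsilon$-disc about $p_0$ contained in $D$. Choose a smooth, compactly supported, $1$-Lipschitz map $r:\mathbb C\to\{|p|\le2\epsilon\}$ which is the identity for $|p|\le\epsilon$. Over a compact set of $(z,w)$,
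$$H(z,w,p)=H^0\big(z,w,p_0+r(p-p_0)\big)\tag{2.2}$$
defines an elliptic equation. A graph with $|w_z-p_0|\le\epsilon$ solves it exactly when it is $J$-holomorphic.

Put $m(t)=t(1+|\log t|)$. Functions with modulus of continuity $Cm$ are called *log-Lipschitz*.

**Lemma 2.1.** *Let $w_1,w_2$ solve an elliptic equation on the unit disc, and suppose $\delta=w_1-w_2$ has no zeros. Then $|d\delta(0)|\le C\,m(|\delta(0)|)$, where $C$ depends only on the bounds for the equation and on $\sup|dw_i|$.*

*Proof.* We may assume $|\delta(0)|\le1$. On a smaller disc, $\delta$ solves a homogeneous linear elliptic system with uniformly smooth coefficients. After uniformly controlled changes of source coordinate and target frame, the system reads $\delta_{\bar z}=a\delta$ with $a$ bounded. Hence $\delta=e^{g+h}$, with $g$ bounded, $h$ holomorphic and $\operatorname{Re}h\le C$.

Set $N=1+|\log|\delta(0)||$. Harnack's inequality gives $|h'|\le CN$ near $0$, so $|\delta|\le C|\delta(0)|$ on a disc of radius $1/(CN)$. The interior gradient estimate on that disc gives the result. ∎

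Thus if disjoint solutions with bounded gradient fill an open set, their tangent field is locally log-Lipschitz. By Osgood's uniqueness theorem, a Lipschitz curve tangent to this field stays in one graph.

**Lemma 2.2.** *Let $\delta\in W^{1,4}_{\rm loc}$ satisfy $|\delta_{\bar z}|\le k|\delta_z|+C\,m(|\delta|)$ on a connected domain, with $k<1$. Then $\delta\equiv0$, or its zeros are isolated and have positive index.*

*Proof.* Work near a zero, where $N=-\log|\delta|\ge1$. Away from the zeros, $g=\log\delta$ satisfies $g_{\bar z}=\mu g_z+a$, with $|\mu|\le k$ and $|a|\le CN$. Eliminating $\operatorname{Im}g$ gives $\operatorname{div}(M\nabla N+\beta)=0$, with $M$ uniformly elliptic and $|\beta|\le CN$.

Fix a smooth concave function $\phi$ which equals $t$ for $t\le1$ and is constant for $t\ge2$. Put $\phi_n(t)=n\phi(t/n)$. Then $v=\phi_n(N)$ is constant near the zeros, and weakly
$$\operatorname{div}\big(M\nabla v+\phi_n'(N)\beta\big)=\phi_n''(N)\,\nabla N\cdot(M\nabla N+\beta)\le C|\phi_n''(N)|\,|\beta|^2\le Cv.$$
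Also $|\phi_n'(N)\beta|\le Cv$. The constants are independent of $n$.

The weak Harnack inequality [GT, Theorem 8.18] bounds $\|v\|_{L^4(B_{2r})}$ by $C\inf_{B_r}v$. Letting $n\to\infty$, either $\delta$ vanishes on $B_r$ or $N\in L^4(B_{2r})$. By connectedness, either $\delta\equiv0$, or $\delta_{\bar z}=\mu\delta_z+a\delta$ with $a\in L^4_{\rm loc}$. In the second case the Bers–Nirenberg representation [AIM] writes $\delta$ locally as a non-vanishing continuous function times a quasiregular map. ∎

## 3. Pseudoholomorphic actions

Let $J_t$, $t\in[0,1]$, be a path of $\omega$-tame almost complex structures on $X$. Constants in this section are uniform in $t$.

### 3.1 Cylinders

Let $\mathcal C_t$ be the set of $J_t$-holomorphic maps $u:G\to\hat X$ whose circles $u_\sigma=u(\cdot+i\sigma)$ represent $\gamma$, and whose energy on $\{|\sigma|\le r\}$ is $O(r)$.

**Lemma 3.1.** *Every $u\in\mathcal C_t$ satisfies*
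$$|du|\le C,\qquad C^{-1}\le\tfrac{d}{d\sigma}\mathcal A(u_\sigma)\le C,\qquad|s\circ u_\sigma-\mathcal A(u_\sigma)|\le C.$$
*In particular $u$ is proper, and it has no non-zero period in $G$.*

*Proof.* Let $e(r)=\int_{|\sigma|\le r}|du|^2$. Apply (2.1) to $u_{\pm r}$, taking $c$ to be the mean of $s$ on each circle. With tameness and Cauchy–Schwarz, this gives
$$C^{-1}e(r)\le\mathcal A(u_r)-\mathcal A(u_{-r})\le\sqrt{2r\,e(r)}+Ce'(r).$$
Hence $e\le C_1(r+e')$. Multiply by $\exp(-r/C_1)$ and integrate from $1$ to $\infty$. Since $e=O(r)$, this bounds $e(1)$ uniformly.

The same holds for translates of $u$. There is no bubbling because $\pi_2(X)=0$, so $|du|\le C$. The other inequalities follow from (2.1), tameness and $|u_\sigma|\ge1$. By properness the periods form a finite subgroup of $\mathbb R/\mathbb Z$, which is trivial because $\gamma$ is primitive. ∎

**Lemma 3.2.** *Let $u,v\in\mathcal C_t$. If $R(u,v)$ has no isolated points and contains $(\zeta_0,\zeta_0')$, then $u(\zeta_0+\cdot)=v(\zeta_0'+\cdot)$.*

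*Proof.* By (P1), $R(u,v)$ is a complex curve. Let $S$ be the normalisation of a component through the given point. The projections $\psi,\psi':S\to G$ are proper and induce the same map on $H_1$. So $\psi-\psi'$ lifts to a holomorphic function $g:S\to\mathbb C$. By Lemma 3.1, $|\operatorname{Im}g|\le C(1+|\operatorname{Im}\psi|)$.

For small $\epsilon>0$, the elementary symmetric functions of $e^{i\epsilon g}$ over the fibres of $\psi$ are holomorphic on $G$ and are $o(e^{2\pi|\sigma|})$. They are therefore constant, and so is $g$. ∎

### 3.2 The moduli space

**Definition 3.3.** A *$J$-action* is a continuous action of $G$ on $X$ whose circle orbits represent $\gamma$, and whose orbit maps $u_x(\zeta)=\zeta\cdot x$ are $J$-holomorphic immersions depending continuously on $x$ in $C^\infty_{\rm loc}$. We write $Y,Z$ for the vector fields generated by $\partial_\vartheta,\partial_\sigma$, and $P$ for the oriented plane field they span.

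A $J_t$-action lifts to $\hat X$, where its orbits are embedded elements of $\mathcal C_t$. Let $\mathcal M$ be the space of pairs $(t,\rho)$ with $\rho$ a $J_t$-action, topologised by $C^\infty_{\rm loc}$-convergence of $u_x$, uniformly in $x$. Let $\mathcal P$ be the Banach manifold of continuous oriented plane fields on $X$.

**Proposition 3.4.** *$\mathcal M$ is compact, and $(t,\rho)\mapsto(t,P)$ embeds it in $[0,1]\times\mathcal P$.*

*Proof.* Take $(t_n,\rho_n)$ with $t_n\to t$. Let $u_n,v_n$ be lifted orbit maps of $\rho_n$, converging to $u,v\in\mathcal C_t$. Each $R(u_n,v_n)$ is empty or a coset of the diagonal. So it cannot meet a small bidisc without meeting its boundary. By (P1), $R(u,v)$ has no isolated points.

Lemma 3.2 now shows that $u(0)=v(0)$ implies $u=v$. It also shows that $u$ is injective, hence immersed by (P2). With Lemma 3.1, the Arzelà–Ascoli argument gives a subsequence converging to a $J_t$-action.

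By Lemma 2.1, $P$ determines the orbits. By Lemma 3.2, it determines their parametrisations. ∎

### 3.3 Adapted fibrations

For $(t,\rho)\in\mathcal M$, define
$$\Theta(x)=\int_{-1/2}^{1/2}\theta(\vartheta\cdot x)\,d\vartheta$$
using a real lift of $\theta$, and let $\mathcal A(x)$ be the action of the circle orbit through $x$. Both $\Theta-\theta$ and $\mathcal A-s$ descend to real functions on $X$. So we obtain a continuous map $F_\rho=(\Theta,\mathcal A):X\to T^2$. Its derivatives along orbits are continuous, and for a uniform constant $M$ they satisfy
$$Y\Theta=1,\qquad Y\mathcal A=0,\qquad|Z\Theta|<M,\qquad Z\mathcal A>1/M.$$

Let $f=(f_1,f_2):X\to T^2$ be the sum of $(\theta,s)$ and a smooth $\mathbb R^2$-valued function. Call $f$ *adapted* to $\rho$ if
$$Yf_1>\tfrac12,\qquad|Yf_2|<\tfrac1{2M^2},\qquad|Zf_1|<M,\qquad Zf_2>1/M.$$
These conditions are convex in $f$ and open in $(t,\rho)$. They imply $df_1\wedge df_2>0$ on $P$, so $f$ is a submersion. Adapted maps exist by the next lemma.

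**Lemma 3.5.** *$F_\rho$ is a uniform limit of smooth maps whose derivatives along $Y,Z$ also converge uniformly to those of $F_\rho$.*

*Proof.* Let $\varphi$ be $\Theta-\theta$ or $\mathcal A-s$, and extend its leafwise differential to a continuous $1$-form $\alpha$. Given $\epsilon>0$, put
$$g(x)=\inf_{c(0)=x}\Big[\varphi(c(1))+\int\big(\epsilon|c'|+\kappa\operatorname{dist}(c',P)-\alpha(c')\big)\Big].$$
Lipschitz curves tangent to $P$ lie in orbits. By compactness there is therefore $\delta>0$ such that $|\varphi(c(1))-\varphi(c(0))-\int_c\alpha|\le\epsilon$ whenever $|c|\le1$ and $\int\operatorname{dist}(c',P)\le\delta$.

Choose $\kappa$ with $\kappa\delta\ge2\|\varphi\|+\|\alpha\|$. Cutting paths into pieces of length one and a remainder gives $\varphi-\epsilon\le g\le\varphi$. Concatenating paths shows that $g$ is Lipschitz, with
$$|(dg-\alpha)(v)|\le\epsilon|v|+\kappa\operatorname{dist}(v,P)$$
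almost everywhere. Now mollify $g$. ∎

## 4. Existence of actions

Call an action *symmetric* if $\iota(\zeta\cdot x)=(-\zeta)\cdot\iota(x)$. In that case $F_\rho$ is odd.

**Theorem 4.1.** *For every $\omega$-tame $J$ there is a $J$-action $\rho$ such that every sufficiently close smoothing $f$ of $F_\rho$, in the sense of Lemma 3.5, is joined to $(\theta,s)$ by a path of submersions. If $J$ is $\iota$-invariant, $\rho$ can be taken symmetric, and for odd $f$ the path can be taken odd.*

Let $J_0$ be the complex structure with holomorphic coordinates $\theta+iTs$ and $x_1+ix_2$. It is tame for large $T$, and we fix such a $T$, large enough for Section 4.4. Join $J_0$ to $J_1=J$ through tame structures. By Lemma 3.1 and Liouville's theorem, the only point of $\mathcal M$ over $t=0$ is the linear action $(0,P_0)$.

We will show that a connected subset of $\mathcal M$ joins $(0,P_0)$ to $t=1$. This suffices, because the path component of submersions containing the adapted maps is locally constant on $\mathcal M$.

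### 4.1 Charts

Using a finite partition of unity, choose an adapted map depending continuously on the point of $\mathcal M$. Extend the partition to a neighbourhood $\mathcal U$ of $\mathcal M$ in $[0,1]\times\mathcal P$. If $\mathcal U$ is small, we obtain a submersion $f_{t,P}$, positive on $P$, for each $(t,P)\in\mathcal U$. These lie in a compact family, and we arrange that $f_{t,P}=(\theta,s)$ near $(0,P_0)$.

By the homotopy exact sequence, the fibres of $f_{t,P}$ are tori on which $(x_1,x_2)$ is a homotopy equivalence. On each fibre, replace $x_1,x_2$ by their harmonic representatives for the induced metric, with corrections of mean zero. Non-zero harmonic $1$-forms on a two-torus have no zeros. So together with $f_{t,P}$, these functions give a diffeomorphism $X\to T^2\times T^2$.

For the rest of this section $(\theta,s)$ denotes the components of $f_{t,P}$. We put $z=\theta+iTs$ and write $w$ for the complex fibre coordinate, so $(z,w)$ identifies $\hat X$ with $G\times\mathbb C$. Write $P$ as
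$$dw=A\,d\theta+B\,ds=p_P\,dz+p_P'\,d\bar z.$$

Let $p_0$ be a mollification of $p_P$ at a fixed small scale. Since $\mathcal M$ is compact, we can choose $\epsilon$, this scale and $\mathcal U$ so that $|p_0-p_P|\le\epsilon$, and so that (2.2) defines an elliptic equation $H$ for $J_t$ with uniform bounds. It is periodic under $z\mapsto z+iT$ and under lattice translations of $w$. Everything depends continuously on $(t,P)\in\mathcal U$.

### 4.2 A boundary value problem

Put $A^\pm(\theta,w)=A|_{s=\pm3/4}$, and let $A^\pm_n$ be its mollification at scale $1/n$. On $G$, consider
$$w_{\bar z}=H_n(z,w,w_z):=\begin{cases}H(z,w,w_z),&|s|\le\frac34,\\ \frac12A_n^\pm(\theta,w),&\frac34<\pm s\le n,\\ 0,&|s|>n.\end{cases}\tag{4.1}$$

**Lemma 4.2.** *For each $(z_0,w_0)$ there is a unique bounded $W^{1,4}_{\rm loc}$ solution of (4.1) with $w(z_0)=w_0$. The $L^4$ norm of $dw$ on any strip of unit height is bounded independently of $n,t,P,z_0,w_0$.*

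*Proof.* Convolution with $\cot\pi z$ is a right inverse $\mathcal K$ of $\partial_{\bar z}$. The operator $\mathcal S=\partial_z\mathcal K$ is an isometry of $L^2(G)$, with kernel $-\pi/\sin^2\pi z$.

For a continuous function $v$, the contraction principle solves $g=H_n(z,v,\mathcal Sg)$ in $L^2$. The solution is uniformly bounded and supported in $|s|\le n$. Schauder's theorem gives a fixed point of $v\mapsto w_0+\mathcal Kg-\mathcal Kg(z_0)$, and this solves (4.1). The $L^4$ bound follows from the Calderón–Zygmund inequality and the exponential decay of the kernel.

The difference of two bounded solutions extends to the Riemann sphere, where it satisfies the hypothesis of Lemma 2.2. The indices of its zeros sum to zero, so it vanishes everywhere or nowhere. ∎

The graphs of these solutions foliate $\{|s|<3/4\}$, invariantly under lattice translations of $w$. Let $P^\sharp=(A^\sharp,B^\sharp)$ be their slope. Choose a smooth even function $\chi\ge0$, supported in $|s|<5/8$, with $\sum_{j\in\mathbb Z}\chi(s+j)=1$. Define a plane field on $X$ by
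$$\Phi_n(t,P)(\theta,s,w)=\sum_j\chi(s+j)\,P^\sharp(\theta,s+j,w).$$
Since $\chi(\pm1/4)=1$,
$$\Phi_n(t,P)|_{s=\pm3/4}=P^\sharp|_{s=\mp1/4}.\tag{4.2}$$
By uniqueness, $\Phi_n:\mathcal U\to\mathcal P$ is continuous. By Lemma 2.1, all the $\Phi_n$ take values in one compact set of uniformly log-Lipschitz fields.

### 4.3 Closing up

Winding numbers are taken in the direction of increasing $\theta$. They decrease with $s$ on crossing a zero of positive index.

**Lemma 4.3.** *Let $A(\theta,w)$ be periodic and log-Lipschitz, and suppose every solution $\ell$ of $\ell'=A(\theta,\ell)$ in $\mathbb C$ is $1$-periodic. Let $w_{\bar z}=\frac12A(\theta,w)$ on a half-cylinder $s\ge s_0$, with $dw$ uniformly bounded in $L^4$ on unit strips. Then $w-\ell$ has non-negative winding on every circle $\{s=\text{const}\}$ where it has no zeros. On a half-cylinder $s\le s_0$, the winding is non-positive.*

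*Proof.* Let $h_\theta$ be the flow of $A$. Each orbit $h_\theta(a)$ is an $s$-independent solution of the equation, so Lemma 2.2 applies to $w-h_\theta(a)$. Its winding $\nu_s(a)$ is thus non-increasing in $s$.

Put $\xi=h_\theta^{-1}(w)$. Then $\nu_s(a)$ is also the winding of $\xi$ about $a$. This holds because $h_\theta$ is a bounded distance from the identity, so $h_\theta(a')-h_\theta(a)$ is homotopic to $a'-a$ as a map $S^1\times\{a\ne a'\}\to\mathbb C^*$.

Suppose $\nu_s(a_0)<0$ for some $s$. The same holds for a nearby $a_1\ne a_0$. Almost all later loops of $\xi$ wind around both points, so they have diameter at least $|a_0-a_1|$. Their diameters are also bounded above, so they stay in a bounded set. Hence translates of $w$ by some sequence $s_j\to\infty$ converge to a solution $w_\infty$ on $G$ which is not an orbit.

Choose $a$ so that $w_\infty-h_\theta(a)$ has a zero. This zero has positive index, so $w-h_\theta(a)$ has infinitely many zeros, and $\nu_s(a)\to-\infty$. On the other hand, choose a circle $s=s_*$ on which $w_\infty-h_\theta(a)$ has no zeros. Then $\nu_{s_j+s_*}(a)$ is eventually constant, a contradiction. The last assertion follows on replacing $z$ by $-z$. ∎

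**Proposition 4.4.** *Suppose $\Phi_n(t_n,P_n)=P_n$ along a sequence $n\to\infty$, and $(t_n,P_n)\to(t,P)\in\mathcal U$. Then $(t,P)\in\mathcal M$.*

*Proof.* After passing to a subsequence, the foliations of $\{|s|<3/4\}$ converge to a foliation with locally log-Lipschitz slope $P^\sharp$. Each leaf extends, as a limit of solutions of (4.1), to a function on $G$. The extension satisfies $w_{\bar z}=\frac12A^\pm$ on the two ends and obeys the bound of Lemma 4.2. By (4.2), $A^\pm=A^\sharp|_{s=\mp1/4}$. So the orbits of $A^\pm$ are loops of leaves, and Lemma 4.3 applies.

Take two extended leaves $u,v$, and put $v'(z)=v(z-iT)$. We compare $u$ and $v'$ on $1/4<s<3/4$. The loop $u|_{s=1/4}$ is an orbit of $A^-$, and $v'|_{s=3/4}$ is an orbit of $A^+$.

Let $U$ equal $u$ for $s\ge1/4$ and be independent of $s$ for $s\le1/4$. Let $V$ equal $v'$ for $s\le3/4$ and be independent of $s$ for $s\ge3/4$. Both solve the equation whose right side is
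$$\tfrac12A^-\ \text{ for } s<\tfrac14,\qquad H\ \text{ for }\tfrac14<s<\tfrac34,\qquad\tfrac12A^+\ \text{ for } s>\tfrac34.$$
If $U\not\equiv V$, all zeros of $U-V$ have positive index by Lemma 2.2. By Lemma 4.3 its winding is at most zero for $s\ll0$ and at least zero for $s\gg0$. So it has no zeros.

Thus $u$ and $v'$ are equal or disjoint on the overlap. It follows that $P^\sharp$ agrees there with its translate, and hence that $P=P^\sharp$. The leaves of $P$ in $\hat X$ are therefore entire graphs over $G$, with bounded gradient, solving $w_{\bar z}=H$. They are $J_t$-holomorphic because $|p_P-p_0|\le\epsilon$.

Each leaf projects quasiconformally onto $G$. So it is conformally equivalent to $G$, and its uniformisation has linear energy growth and lies in $\mathcal C_t$. Let $u_x$ be the uniformisation with $u_x(0)=x$. If $x_j\to x$, every limit of $u_{x_j}$ supplied by Lemma 3.1 is tangent to $P$. It lies in the leaf through $x$, so it equals $u_x$ by Lemma 3.2. Hence $\zeta\cdot x=u_x(\zeta)$ is a $J_t$-action with plane field $P$. ∎

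### 4.4 The index

We use the fixed point index for compact maps on open subsets of an absolute neighbourhood retract [GD]. It has the excision and homotopy properties, and it equals one for a map taking a closed ball into its interior.

Near $(0,P_0)$ the chart is linear, and $H=0$ when $t=0$. The right side of (4.1) is then supported in $|s|\ge3/4$. The decay of the kernel of $\mathcal S$ gives
$$|w_z|\le Ce^{-\pi T/4}\sup|A|\qquad\text{on }|s|\le5/8,$$
with $C$ absolute. So if $T$ was chosen large, every $\Phi_n(0,\cdot)$ maps a small closed ball $\mathcal B$ about $P_0$ into its interior.

*Proof of Theorem 4.1.* Suppose no connected subset of $\mathcal M$ joins $(0,P_0)$ to $t=1$. Since $\mathcal M$ is compact, there is an open set $\mathcal V\ni(0,P_0)$ with $\overline{\mathcal V}\subset\mathcal U\cap\{t<1\}$ and $\partial\mathcal V\cap\mathcal M=\emptyset$. Take $\mathcal B$ inside its slice $\mathcal V_0$ at $t=0$.

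By Proposition 4.4, for large $n$ there are no fixed points of $\Phi_n$ on $\partial\mathcal V$, and those in $\mathcal V_0$ lie in $\mathcal B$. The index is then one at $t=0$ and zero at $t=1$. This contradicts homotopy invariance.

If $J$ is $\iota$-invariant, take all $J_t$ invariant and restrict to invariant plane fields. By Proposition 3.4 their actions are symmetric, and the odd part of an adapted map is adapted. With odd charts and even mollifiers, (4.1) is preserved by $(z,w)\mapsto(-z,-w)$. The same argument then applies. ∎

## 5. Stretching along Lagrangian tori

We return to the linear coordinates of Section 2.1. Let $L=\bigsqcup L_j$ be as in Theorem 1.1. Since $L_j$ is essential, $H_1(L_j)$ injects into $H_1(X)$ and spans a rational Lagrangian plane $\Pi_j$. Assume in this section that $\gamma\in\Pi_j$ for all $j$.

### 5.1 The neck

Choose disjoint Weinstein charts $(q,p)$ about the $L_j$, with $\omega=dq\wedge dp$. Let $U_j=\{|p|<\epsilon\}$ be relatively compact in its chart, and put $U=\bigcup U_j$. Set
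$$h(y)=\epsilon\sqrt{1+|y|^2},\qquad p=\nabla h(y),\qquad y\in\mathbb R^2.$$
The coordinates $\xi=q+iy$ identify $U_j$ with $(\mathbb C/\mathbb Z)^2$, and $\omega=dd^ch$ there.

For large $R$, choose a tame structure $J_R$ which is this complex structure on $\{|y|\le R\}$ and is independent of $R$ outside $U$. Let $\rho_R$ be a $J_R$-action given by Theorem 4.1. The constants of Section 3 depend on $R$. In this section, $C$ does not.

### 5.2 The area bound

**Lemma 5.1.** *Each orbit of $\rho_R$ in $\hat X$ meets each component of the preimage of $U$ in $\omega$-area at most $C$.*

*Proof.* The form $ds=\omega(\gamma,\cdot)$ vanishes on every $\Pi_j$, so it is exact near $\overline U$. Hence there is a smooth $\tau:\hat X\to\mathbb R$ which is locally constant on the preimage of $U$, and such that $\tau-s$ descends to $X$.

Fix an orbit $u$ and $c\in\mathbb R$. Let $a(r)$ be the $\omega$-area of the part of $u$ in $\{|\tau-c|\le r\}$. By Lemma 3.1, $\tau\circ u$ is proper and $a(r)=O(r)$, with a constant depending on $R$.

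For almost every $r$, the levels $\tau=c\pm r$ cut the orbit in smooth $1$-cycles, each homologous to $\gamma$. Let $l(r)$ be their total Euclidean length. Applying (2.1) to each component gives
$$a(r)\le2r+C(l+l^2).$$
Wherever $d\tau\ne0$, the structure $J_R$ is independent of $R$, so Euclidean area is at most $C$ times $\omega$-area. The coarea formula gives $l\le Ca'$ almost everywhere. Therefore
$$a(r)\le2r+C_1\big(1+a'(r)^2\big).$$

Put $e(r)=a(r)-2r-C_1$. Where $e\ge16C_1$, we have $e'\ge\frac12\sqrt{e/C_1}$. Since $a$ is non-decreasing, $e(1)>16C_1$ would force quadratic growth, contradicting $a=O(r)$. So $a(1)\le17C_1+2$. Each component in the statement lies in a level of $\tau$, which proves the lemma. ∎

### 5.3 Convergence near the Lagrangian

**Lemma 5.2.** *The class $\gamma$ belongs to $H_1(L_j;\mathbb Z)$. As $R\to\infty$, the orbit maps of $\rho_R$ through points $\xi$ with $|y|\le2$ converge in $C^\infty_{\rm loc}(G)$ to $\zeta\mapsto\xi+\gamma\zeta$, uniformly in $\xi$.*

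*Proof.* Lift such an orbit to $u:G\to\hat X$, with $u(0)$ in a component $\hat U$ of the preimage of $U_j$. Take a regular value $R'\in(R-1,R)$ of $|y\circ u|$. Let $\Omega$ be the component of $u^{-1}(\hat U\cap\{|y|<R'\})$ containing $0$. It is relatively compact, because $\tau\circ u$ is proper.

The map $y$ is harmonic on $\Omega$. Write $Q=\int_{\partial\Omega}\partial_n|y|$, and let $h'$ be the radial derivative of $h$. By Stokes' theorem,
$$\int_\Omega u^*\omega=h'(R')\,Q,\qquad E:=\int_\Omega|\nabla y|^2=R'Q.$$
Since $h'(R')\to\epsilon$, Lemma 5.1 gives
$$E\le CR.\tag{5.1}$$

No component of $G\setminus\Omega$ is a compact disc. The boundary of such a disc would be contractible in $\hat X$, and hence in $\hat U$. So its area could be computed with the primitive $d^ch$. This gives $-h'(R')\int\partial_n|y|<0$, where $n$ points out of $\Omega$, which is impossible. Thus $\Omega$ is a disc or an essential annulus.

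On a simply connected domain, Fourier expansion and conformal invariance give
$$\int|y-y(0)|^2\,d\mu\le\frac1{2\pi}\int|\nabla y|^2,\tag{5.2}$$
where $\mu$ is harmonic measure from $0$. If $\Omega$ were a disc, we would get $(R'-2)^2\le CR$. So for large $R$ it is an essential annulus, and $\gamma\in H_1(L_j;\mathbb Z)$.

Choose a conformal map $\psi:\{a<\operatorname{Im}t<b\}\to\Omega$ from an annulus in $G$, homotopic to the inclusion, with $\psi(0)=0$. Put $d=\min(-a,b)$. In the rectangle $|\operatorname{Re}t|<1/2$, the horizontal sides have harmonic measure at least $e^{-\pi d}$. This follows by comparison with $\cos(\pi\operatorname{Re}t)\,e^{\pi(\pm\operatorname{Im}t-d)}$. Applying (5.2) to the rectangle and using (5.1), we obtain
$$e^{-\pi d}\le C/R.$$

Write $\xi\circ u\circ\psi=\gamma t+g(t)$, with $g$ single-valued and holomorphic. The derivative $g'$ has no constant Fourier mode, and $\int|g'|^2\le E$. Hence on $|\operatorname{Im}t|\le d/2$,
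$$|g'|\le C\sqrt E\,e^{-\pi d}\le CR^{-1/2}.$$

Finally, the maps $\psi$ are injective and essential, fix $0$, and have domains exhausting $G\cong\mathbb C^*$. By the theorems of Montel and Hurwitz they converge to the identity. ∎

### 5.4 A fibration fitted to the Lagrangian

**Proposition 5.3.** *There is a submersion $f=(f_1,f_2):X\to T^2$, joined to $(\theta,s)$ through submersions, such that $f_2=c_j+\langle\gamma,p\rangle$ near $L_j$ for constants $c_j$, and $f_1|_{L_j}$ is a submersion. If $\iota(L)=L$, all these maps can be taken odd.*

*Proof.* Define $F_\infty:U\to T^2$ by the formulas of Section 3.3, applied to the action $\xi\mapsto\xi+\gamma\zeta$. This map is smooth. Its second component is $c_j+\langle\gamma,p\rangle$, and its first component has derivative one along the circles. Its Jacobian along orbits is $\operatorname{Hess}h(\gamma,\gamma)>0$.

Let $f^R$ be a smoothing of $F_{\rho_R}$ as in Lemma 3.5, with error at most $1/R$ and close enough for Theorem 4.1. Fix a cutoff $\chi(|y|)$ which is one near $L$ and supported in $|y|<2$. Put
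$$f^{R,\kappa}=f^R+\kappa\chi\,(F_\infty-f^R),\qquad0\le\kappa\le1.$$

By Lemma 5.2, $f^R-F_\infty\to0$ uniformly on $|y|\le2$. The derivatives of both maps along the generators of $\rho_R$ converge there to the same invertible matrix-valued function. So for large $R$ every $f^{R,\kappa}$ is a submersion. Take $f=f^{R,1}$.

If $\iota(L)=L$, choose the Weinstein charts equivariantly. On an invariant component, $\iota$ acts by $-1$ on $H_1$, so it is conjugate to $q\mapsto-q$. We can then take $J_R$ invariant, $\rho_R$ symmetric and $f^R$ odd. ∎

## 6. Symplectic consequences

### 6.1 Lagrangian tori

*Proof of Theorem 1.1.* We first arrange the hypotheses of Section 5. Disjoint components have intersection number zero, so the planes $\Pi_j$ meet pairwise in non-zero subspaces. Such planes either share a line or lie in one hyperplane. In the second case, being Lagrangian, they all contain its characteristic line. So $\bigcap\Pi_j$ is non-zero and rational, and contains a primitive vector $\gamma$.

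Choose a rational linear form $\omega'$ close to $\omega$ and vanishing on every $\Pi_j$. Then $\omega'|_L$ is small and exact, so $\omega'-d\beta$ vanishes on $L$ for a small $1$-form $\beta$. By Moser's theorem a small isotopy makes $L$ Lagrangian for $\omega'$. It respects the framings, and it is equivariant if we average $\beta$. So we may assume $\omega$ is rational.

Apply Proposition 5.3. By Ehresmann's theorem, the path of submersions is induced by an ambient isotopy, which is equivariant in the odd case. After this isotopy, $L_j\subset\{s=c_j\}$ and $\theta|_{L_j}$ is a submersion. Since $\gamma\in H_1(L_j)$, the torus $L_j$ meets each flat fibre $\{\theta=\text{const},\ s=c_j\}$ in one essential simple closed curve.

Run curve shortening in all these fibres at once. The flow exists for all time, preserves embeddedness and disjointness, and makes the curvature tend uniformly to zero [Gra]. Being a graph over a closed geodesic is an open condition which the flow preserves. By compactness, after finite time the components in each level of $s$ are disjoint graphs $x_2=g_j(\theta,x_1)$, in suitable integral coordinates. Deform each $g_j$ linearly to its mean. This keeps the graphs disjoint and ends at linear tori.

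Both operations commute with $\iota$, and they extend to ambient isotopies. The final tori have tangent planes $\Pi_j$, so they are Lagrangian for the original form.

Since $f_2=c_j+\langle\gamma,p\rangle$ near $L_j$, its Lagrangian framing is given by the normal to the level of $f_2$. The isotopy carries this to the framing given by $\partial_s$, which is the Lagrangian framing of the linear torus. ∎

### 6.2 Luttinger surgery

*Proof of Corollary 1.2.* The diffeomorphism type of a Luttinger surgery depends only on the framed torus, the surgery curve and the coefficient [ADK]. By the proof above, we may take the tori to be linear and framed by $\partial_s$. After small translations they lie in distinct fibres of $s:X\to S^1$. Each surgery then amounts to cutting along that fibre and regluing by a twist of $T^3$ along the torus. The result is still a $T^3$-bundle over $S^1$. ∎

### 6.3 Kummer surfaces

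Use the standard symplectomorphism $(\mathbb C^2\setminus0)/\pm1\cong T^*S^2\setminus S^2$ at each fixed point of $\iota$. This identifies $K\setminus\bigcup V_i$ with $(X\setminus\operatorname{Fix}\iota)/\iota$. Cotangent fibres correspond to special Lagrangian planes in $\mathbb C^2$. For either choice of orientation, they form a two-sphere in the oriented Grassmannian.

A linear Lagrangian torus which misses $\operatorname{Fix}\iota$ descends to a *linear torus* in $K$. Any other passes through four fixed points. Near each of them, a compactly supported Hamiltonian rotation $\xi\mapsto e^{i\phi(|\xi|)}\xi$ makes it special Lagrangian. Its quotient then closes up to a Lagrangian sphere in $K$, which we call a *linear sphere*.

*Proof of Theorem 1.3.* (1) The preimage of the torus in $X$ is an $\iota$-invariant union of Lagrangian tori. Each component is essential, because $H_2(X\setminus\operatorname{Fix}\iota)=H_2(X)$ and $H_2(K)$ is torsion-free. The equivariant isotopy of Theorem 1.1 keeps this union away from the fixed points, so it descends to an isotopy of the torus in $K$.

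(2) After a local Hamiltonian isotopy, the sphere agrees with a cotangent fibre near each of the four intersection points. It then lifts to an embedded $\iota$-invariant Lagrangian torus $\tilde L\subset X$, a double cover branched at four fixed points.

For an arc $c\subset\tilde L$ between two of these points $x,x'$, the loop $c-\iota c$ has class $2(x'-x)$ modulo two. The four points are distinct, so $H_1(\tilde L;\mathbb Z/2)$ injects into $H_1(X;\mathbb Z/2)$. Hence $\tilde L$ is essential.

Theorem 1.1, followed by the local rotations above, gives an equivariant isotopy $\tilde L_t$ from $\tilde L$ to the lift of a linear sphere. Near each of the four fixed points, $\tilde L_t$ is the graph of an odd function over its tangent plane. Cutting off this function, we may assume that $\tilde L_t$ coincides with the plane there.

Choose the final rotations so that each path of oriented tangent planes starts and ends in the same two-sphere of special Lagrangian planes. The oriented Grassmannian is simply connected, so the path is homotopic into that two-sphere relative to its ends. Realise the homotopy by rotating small concentric three-spheres by elements of $SO(4)$, which commute with $\iota$.

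Now every $\tilde L_t/\iota$ agrees with a cotangent fibre near each of the four $V_i$. These surfaces close up to a smooth isotopy of spheres in $K$. ∎
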